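\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Proj}{Proj}
\newtheorem{theoremin}{Theorem}
\newtheorem{definitionin}{Definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{claim}{Claim}
\newtheorem*{rmk}{Remark}

\title{K\"ahler Ricci flow on Fano manifolds below Tian's threshold}
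\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We lower the constant $\frac{n}{n+1}$ in Tian's criterion in every dimension
$n\ge2$. The K\"ahler Ricci flow on a Fano manifold $M^n$ converges to a
K\"ahler Einstein metric if $\alpha_G(M)>\frac{n}{n+1}-\frac{1}{300(n+1)^2}$.
The same constant works in the criterion of Chen and Wang for tamed flows.
From level $150(n+1)^4$ on, their criteria need no tamed condition. These
results come from an estimate for destabilizing valuations in which the order
$n^{-2}$ of the gain is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we weaken the conditions on $\alpha$-invariants under which the
K\"ahler Ricci flow is known to converge. Throughout, $M$ is a Fano manifold of
dimension $n\ge2$, the flow is the normalized one in $2\pi c_1(M)$, and $G$ is a
compact subgroup of $Aut(M)$.

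In 1987, Tian \cite{T1} proved that $M$ has a KE (K\"ahler Einstein) metric if
$\alpha_G(M)>\frac n{n+1}$. Later he gave criteria involving a single level of
the anticanonical ring \cite{T2}. Chen and Wang \cite{CW1} proved such criteria
for the flow, in the following terms.

\begin{definitionin}
The flow is tamed by $\nu$ if $K_M^{-\nu}$ is very ample and
$\log\sum_\beta|S_\beta|^2$ is bounded on $M\times[0,\infty)$. Here
$\{S_\beta\}$ is an orthonormal basis of $H^0(K_M^{-\nu})$, and all norms come
from the evolving metric.
\end{definitionin}

\begin{definitionin}
$\alpha_{\nu,k}$ is the infimum of $\nu\cdot\lct(M;|W|)$ over all
$k$-dimensional subspaces $W\subset H^0(K_M^{-\nu})$.
\end{definitionin}

They showed that a flow tamed by $\nu$ converges if
$\alpha_{\nu,1}>\frac n{n+1}$. It also converges if
$\alpha_{\nu,2}>\frac n{n+1}$ and
$\frac1{\alpha_{\nu,1}}+\frac{n-1}{(n+1)\alpha_{\nu,2}}<2$. It is now known that
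every flow is tamed by some $\nu$ (\cite{CW2}, see also \cite{Ba}). Macbeth
\cite{Ma} studied criteria for larger $k$.

The constant $\frac n{n+1}$ has remained. Odaka and Sano \cite{OS} proved the
algebraic form of Tian's criterion. Fujita \cite{F1} proved that a Fano manifold
with $\alpha(M)=\frac n{n+1}$ is K-stable, which is the best general threshold
that we know of. For singular Fano varieties the constant cannot be lowered: Liu
and Zhuang \cite{LZ} found examples with $\alpha=\frac n{n+1}$ that are not
K-polystable. Recently Liu and Wu \cite{LW} found K-unstable singular examples
with $\frac{n-1}n<\alpha<\frac n{n+1}$.

For manifolds the constant can be lowered. Put
\[
 a_n=\frac n{n+1}-\frac1{300(n+1)^2}.
\]

\begin{theoremin}\label{t1}
If $\alpha_G(M)>a_n$, then $M$ has a KE metric, and the flow converges to a KE
metric exponentially fast. If $\alpha(M)>a_n$, then $M$ is K-stable.
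\end{theoremin}

\begin{theoremin}\label{t2}
If the flow is tamed by $\nu$ and $\alpha_{\nu,1}>a_n$, then it converges to a
KE metric exponentially fast.
\end{theoremin}

At high levels, both the tamed condition and the extra inequality in the second
criterion of Chen and Wang can be dropped.

\begin{theoremin}\label{t3}
If $\alpha_{\nu,k}\ge\frac n{n+1}$ for one $\nu\ge150(n+1)^4$ and one
$k\le n+1$, then $M$ is K-stable, and the flow converges to a KE metric
exponentially fast.
\end{theoremin}

Algebraically, Tian's criterion is the inequality $S(v)\le\frac n{n+1}T(v)$
between the mean and the maximal vanishing order along a valuation \cite{F2}.
The three theorems follow from the next one, whose notation is recalled in
Section 2. Put
\[
 \delta_0=1-\frac1{50(n+1)}.
\]

\begin{theoremin}\label{t4}
Suppose $M\not\cong\CP^n$. Let $v$ be a special valuation with central fiber
$M_0$. If $A(v)\le S(v)$ and $\delta(M_0)\ge\delta_0$, then $S(v)<a_nT(v)$.
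\end{theoremin}

The order $n^{-2}$ of this gain is optimal. On $\CP^1\times\CP^{n-1}$, the order
of vanishing along $\CP^1\times\{pt\}$ satisfies the hypotheses, with $A=S=n-1$
and $T=n$. So $S/T=\frac n{n+1}-\frac1{n(n+1)}$.

Theorem \ref{t4} is a quantitative form of Fujita's analysis of the equality
$S=\frac n{n+1}T$ in \cite{F1}. Near equality, the Okounkov body is almost a
cone, and we exclude this by integrality. If $v$ is suitably close to a
valuation with a center $Z$ of positive dimension, we use that $Z$ has
anticanonical degree at least one. Otherwise, we use that the initial form of a
local coordinate has a pole of order at least one on $M_0$. This leaves only a
case resembling $\CP^n$, which is ruled out by the volume gap in the recent
preprint of Li, Miao and Zhang \cite{LMZ}.

Section 2 fixes notation and lists the results that we quote. Section 3 treats
centers of positive dimension. Section 4 treats point centers and proves Theorem
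\ref{t4}. Section 5 contains the applications.

\begin{rmk}
The example above suggests that $\frac{n-1}n$ can replace $a_n$ in Theorem
\ref{t1}. We have not proved this in general. We prove it when $|-K_M|$ is base
point free and $(-K_M)^n\le(n/2)^n$ (Proposition \ref{free}). The number $300$
is not optimized, and we do not claim that the order $n^{-2}$ is optimal in
Theorem \ref{t1}.
\end{rmk}

\section{Estimates for Valuations}

\subsection{Basic Invariants}

Write $L=-K_M$, $V=L^n$, $R_m=H^0(M,mL)$ and $R=\bigoplus R_m$. Let $v$ be a
nontrivial quasi-monomial valuation, with log discrepancy $A(v)$. The jumping
numbers of $v$ on $R_m$, divided by $m$, have a limit distribution. It is the
distribution of a linear function $t$ on an $n$-dimensional Okounkov body, and
its support is $[0,T(v)]$. We write $\E$ and $\Prob$ for averages and
proportions on such a body. Then $S(v)=\E t$ and $\delta(M)=\inf A/S$
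(see \cite{BJ}). Define the \emph{defect}
\[
 \D(v)=nT(v)-(n+1)S(v).
\]
It is nonnegative by \cite{F2}. If $T(v)=n+1$, then $S(v)\le n$, and
\begin{equation}\label{goal}
 S(v)<a_nT(v)\iff\D(v)>\tfrac1{300}.
\end{equation}
We have $\alpha(M)=\inf A/T$, and $\alpha_G(M)\le A(v)/T(v)$ for $G$-invariant
$v$. If $v\ge\nu\lambda$ on a $k$-dimensional subspace of $R_\nu$, then
$\alpha_{\nu,k}\le A(v)/\lambda$.

A divisorial valuation is \emph{special} if, up to scaling, it is induced by a
special test configuration. Its central fiber $M_0=\Proj\gr_vR$ is a klt Fano
variety, and $\gr_vR_m=H^0(M_0,-mK_{M_0})$ for divisible $m$.

\begin{lemma}\label{conc}
Suppose $0<\theta\le1$, $\rho\ge0$ and $\Prob(t\le\theta T)\ge\rho^n$, where
$T=T(v)$. Then $\D(v)\ge T(\rho-\theta)(1+\rho)$.
\end{lemma}
\begin{proof}
We may assume $\rho>\theta$. By the Brunn--Minkowski inequality,
$h(x)=\Prob(t\le xT)^{1/n}$ is concave on $[0,1]$. So it lies above the broken
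line through $(0,0)$, $(\theta,\rho)$ and $(1,1)$. Hence
\[
 \frac{\D}T=(n+1)\int_0^1h^n\,dx-1
 \ge\theta\rho^n+(1-\theta)\sum_{i=0}^n\rho^i-1
 =(\rho-\theta)\sum_{i=0}^{n-1}\rho^i.\qedhere
\]
\end{proof}

\subsection{Known Results}

We use Nadel vanishing and asymptotic multiplier ideals as in \cite{La},
together with the inequality $v(\J(\fb^\vartheta))\ge\vartheta v(\fb)-A(v)$. We
also use Gr\"unbaum's inequality: a half space containing the barycenter of an
$n$-dimensional convex body contains at least the proportion
$(\frac n{n+1})^n>\frac1e$ of it.

\begin{proposition}\label{opt}
If $\delta(M)\le1$, there is a special valuation with
$A/S=\delta(M)=\delta(M_0)$ \cite{BLZ,LXZ}. If $M$ has no KE metric, then
$\delta(M)\le1$, and this valuation can be chosen $G$-invariant (by \cite{BHLX}
if $\delta(M)<1$, and by \cite{DS,BLZ} if $\delta(M)=1$). For every special
valuation, $\delta(M)\ge\min\{1,\delta(M_0)\}$ \cite{BL}.
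\end{proposition}

\begin{proposition}[\cite{Xu}, with {\cite[\S7]{JM}} for the local form]
\label{xu}
Let $\fb_\bullet$ be a nonzero graded sequence of ideals such that
$\J(\fb_\bullet)$ vanishes along a subvariety $Z\subset M$. Then there is a
nontrivial quasi-monomial valuation $u$ whose center contains $Z$ and which
satisfies $A(u)\le u(\fb_\bullet)=\inf_mu(\fb_m)/m$.
\end{proposition}

\begin{proposition}[\cite{LMZ}]\label{gap}
If $M\not\cong\CP^n$, then $\min\{1,\delta(M)\}^n\,V\le2n^n$.
\end{proposition}

In \cite{LMZ} this is stated for the greatest Ricci lower bound, which equals
$\min\{1,\delta(M)\}$ by \cite{BBJ}.

\begin{proposition}\label{flow}
If $M$ has a KE metric, the flow converges to a KE metric exponentially fast
(Perelman, \cite{TZ,CS}). Otherwise the following holds
\cite{CW2,CSW,HL,BLXZ}.

The flow converges to a klt Fano variety $M_\infty$, smoothly on its regular
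part, and the limit metric has bounded local potentials. There is a nontrivial
quasi-monomial valuation $v$ such that $\gr_vR$ is finitely generated and
$W=\Proj\gr_vR$ is a klt Fano variety. The variety $M_\infty$ is a special
degeneration of $W$, equivariant for the torus $\mathbb T$ given by the grading.
Moreover:
\begin{enumerate}
\item If $\delta(M)=1$, then $v$ is special, $A(v)=S(v)$ and $\delta(W)=1$.
\item If $\delta(M)<1$, then $v$ minimizes $A+\log\E e^{-t}$, and the minimum is
negative. Every $\mathbb T$-invariant divisorial valuation $\phi$ on $W$
satisfies $A_W(\phi)\ge\tilde S_W(\phi)$, where $\tilde S_W$ is the mean
vanishing order with weight $e^{-t}/\E e^{-t}$.
\end{enumerate}
\end{proposition}

\section{Centers of Positive Dimension}

\subsection{Enlarging the Center}

By a \emph{filtration} we mean a function $\ff$ from homogeneous elements of $R$
to $[0,\infty]$ whose superlevel sets in each $R_m$ are subspaces, and which
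satisfies $\ff(ss')\ge\ff(s)+\ff(s')$. Let $\fb_m(\ff,\lambda)$ be the base
ideal of $\{s\in R_m:\ff(s)>m\lambda\}$.

\begin{definition}
A pair $P=(u,c)$ consists of a nontrivial quasi-monomial valuation $u$ whose
center has positive dimension, and a number $c\ge0$. We regard $P$ as the
filtration $s\mapsto u(s)+cm$ on $R_m$, and put $A(P)=A(u)+c$, $S(P)=S(u)+c$.
\end{definition}

The next lemma follows the treatment of log canonical slopes in \cite{XZ}.

\begin{lemma}\label{lift}
Suppose $\lambda<\lambda_{\max}=\sup\{\ff(s)/m:0\ne s\in R_m\}$, and the zero
set of $\J(\fb_\bullet(\ff,\lambda))$ has positive dimension. Then there is a
pair $P\ge\ff$ with $A(P)\le\lambda$.
\end{lemma}
\begin{proof}
Take $u$ from Proposition \ref{xu}, and put
$\beta(\mu)=u(\fb_\bullet(\ff,\mu))$ for $\mu<\lambda_{\max}$. This function is
nondecreasing and vanishes for $\mu<0$. Multiplying sections shows that it is
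convex. Also $\beta(\lambda)\ge A(u)>0$. So a supporting line at $\lambda$ has
the form $k(\mu-c)$, with $k>0$ and $c\ge0$. For $0\ne s\in R_m$, let $\mu$
increase to $\ff(s)/m$. This gives $u(s)\ge k(\ff(s)-cm)$. Since
$A(u)\le k(\lambda-c)$, we can take $P=(u/k,c)$.
\end{proof}

\begin{lemma}\label{move}
Let $u$ be a quasi-monomial valuation centered at a closed point $y$. If
$A(u)+u(\fm_y)<\lambda<T(u)$, then there is a pair $P\ge u$ with
$A(P)\le\lambda$.
\end{lemma}
\begin{proof}
Suppose not. By Lemma \ref{lift}, the ideal
$I=\J(\fb_\bullet(u,\lambda)^\vartheta)$ has a finite zero set for every
$\vartheta<1$. Nadel vanishing gives $H^1(M,I)=0$, so $\OO_M/I$ has length at
most one. For $\vartheta$ close to $1$, however,
$u(I)\ge\vartheta\lambda-A(u)>u(\fm_y)$. So $I_y\subsetneq\fm_y$, a
contradiction.
\end{proof}

\subsection{Lower Bound of the Defect}

\begin{proposition}\label{pos}
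Suppose $\delta(M)\ge\delta_0$. Let $v$ be a divisorial valuation with
$T(v)=n+1$ and $A(v)\le S(v)$. If there is a pair $P_0\ge v$ with
$A(P_0)\le A(v)+\frac14$, then $\D(v)>\frac1{130}$.
\end{proposition}

\begin{proof}
Put $\Phi(P)=A(P)-\frac12S(P)$. Then
$\Phi(P_0)\le\frac12S(v)+\frac14\le\frac n2+\frac14$. Every pair satisfies
$\Phi(P)\ge(\delta_0-\frac12)S(P)\ge0$. Therefore
\begin{equation}\label{bounds}
 \Phi(P)\le\Phi(P_0)\quad\Longrightarrow\quad
 S(P)\le n+0.54,\qquad A(P)\le n+0.52.
\end{equation}

\begin{claim}
There is a pair $P\ge v$ with $\Phi(P)\le\Phi(P_0)$, such that
$\Phi(P')\ge\Phi(P)$ for every pair $P'\ge P$.
\end{claim}

We follow the ordering principle of Brezis and Browder \cite{BB}. Choose pairs
$P_{i+1}\ge P_i$ inductively, with
\[
 \Phi(P_{i+1})\le\min\Big\{\Phi(P_i),\ \inf_{P'\ge P_i}\Phi(P')+2^{-i}\Big\}.
\]
The sequences $\Phi(P_i)$ and $S(P_i)$ are monotone and bounded. So $A(P_i)$
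converges to some $\lambda<n+1$. Let $\ff=\sup_iP_i\ge v$.

Fix $m$ with $\fb_m=\fb_m(\ff,\lambda)\ne0$. For large $i$, we have
$P_i(s)>mA(P_i)$ for all $s$ in a basis of $\{\ff>m\lambda\}\subset R_m$.
Writing $P_i=(u_i,c_i)$, this says $u_i(\fb_m)>mA(u_i)$. So $\J(\fb_m^{1/m})$
vanishes on the center of $u_i$. For divisible $m$ this ideal is
$\J(\fb_\bullet)$. Lemma \ref{lift} now gives a pair $P\ge\ff$ with
$A(P)\le\lambda$. Since $S(P)\ge S(P_i)$, we get $\Phi(P)\le\lim\Phi(P_i)$. Any
pair $P'\ge P$ satisfies $\Phi(P')\ge\Phi(P_{i+1})-2^{-i}$ for all $i$. Claim 1
follows.

\medskip
Write $P=(u,c)$. Let $Z$ be the center of $u$, and let $z=\dim Z\ge1$. On a
suitable log smooth model, $u$ is monomial along a stratum
$\Sigma=\{f_1=\dots=f_k=0\}$, with $\mathbb Q$-linearly independent weights. Take
a general point $q\in\Sigma$, with image $y\in Z$. Choose
$y_1,\dots,y_z\in\fm_y$ restricting to coordinates on $Z$, and complete the $f_i$
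and $y_j$ to coordinates at $q$.

Order the monomials first by their $u$-weight $t$, then by their total degree
$Y$ in the $y_j$, and then lexicographically. The exponents of the lowest terms
of sections define an Okounkov body $\Delta\subset\mathbb R^n_{\ge0}$. The
functions $t$ and $Y$ are linear on $\Delta$, and $\E t=S(u)$. If $u(s)=0$, the
lowest term of $s$ is that of $s|_Z$. So the subspace $\mathbb R^z$ of
$y$-exponents contains an Okounkov body $\Delta_Z\subset\Delta$ of $L|_Z$, and
\begin{equation}\label{deg}
 z!\vol(\Delta_Z)=L^z\cdot Z\ge1.
\end{equation}
Define a function $\ell$ on $\Delta$ by requiring that the slice parallel to
$\mathbb R^z$ through a given point have volume $\ell^z/z!$.

\begin{claim}
$\E\ell\le2(z+1)^2/z$.
\end{claim}

This is a first variation, in the spirit of \cite{AZ}. Let $u_\eta$ be the
monomial valuation obtained from $u$ by giving each $y_j$ the weight $\eta>0$.
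It is centered at $y$, and
\[
 u_\eta\ge u,\qquad A(u_\eta)=A(u)+z\eta,\qquad u_\eta(\fm_y)\le\eta.
\]
By (\ref{bounds}), $T(u_\eta)\ge T(u)\ge n+1-c>A(u)$. So for small $\eta$, Lemma
\ref{move} applies to $u_\eta$ with any $\lambda$ slightly larger than
$A(u)+(z+1)\eta$. Let $(u',c')$ be the resulting pair. Then
$P'=(u',c'+c)\ge P$, with $A(P')\le\lambda+c$ and $S(P')\ge S(u_\eta)+c$. Claim
1 gives
\begin{equation}\label{var}
 S(u_\eta)-S(u)\le2(z+1)\eta.
\end{equation}

Let $G_\eta$ be the concave transform of $u_\eta$ on $\Delta$ \cite{BC}. Then
$S(u_\eta)=\E G_\eta$ and $G_\eta\ge t$. For a fixed section $s$ and small
$\eta$, the value $u_\eta(s)$ is computed by the lowest term of $s$. So
$G_\eta\ge t+\eta Y$ on the convex hull of any finitely many points given by
sections, once $\eta$ is small. These hulls exhaust the interior of $\Delta$.
Thus (\ref{var}) implies $\E Y\le2(z+1)$.

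Among subsets of $\mathbb R^z_{\ge0}$ of volume $\ell^z/z!$, the simplex
$\{Y\le\ell\}$ has the least mean of $Y$, namely $\frac z{z+1}\ell$. Hence
$\E Y\ge\frac z{z+1}\E\ell$, which proves Claim 2.

\begin{claim}
Put $b=n+1-c$. Then $\D(v)\ge z\,\E\big[(b-t)_+/\ell\big]$.
\end{claim}

Fix a rational $a\in(0,1)$. For divisible $m$, choose $h\in R_{(1-a)m}$ with
$u(h)=v(h)=0$. The codimension of $\{u\ge m\mu\}+hR_{am}$ in $R_m$ is
\[
 \dim\big(R_m/\{u\ge m\mu\}\big)-\dim\big(R_{am}/\{u\ge m\mu\}\big).
\]
After division by $\dim R_m$, it tends to $\Prob(t<\mu)-a^n\Prob(at<\mu)$. The
same holds for $v$. In $R_m$ we have
$\{v\ge m\lambda\}\subset\{u\ge m(\lambda-c)\}$. Comparing codimensions and
integrating over $\lambda\in[0,n+1]$, we obtain
\begin{equation}\label{mono}
 (T(v)-S(v))-a^n(T(v)-aS(v))\ \ge\
 \frac1{\vol\Delta}\Big(\int_\Delta-\int_{a\Delta}\Big)(b-t)_+ .
\end{equation}

Now $a\Delta+(1-a)\Delta_Z\subset\Delta$, and $t$ is constant on slices. By
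(\ref{deg}) and the Brunn--Minkowski inequality, adding $(1-a)\Delta_Z$ to a
slice of volume $(a\ell)^z/z!$ multiplies its volume by at least
$1+z(1-a)/\ell$. So the right side of (\ref{mono}) is at least
$z(1-a)a^n\,\E[(b-t)_+/\ell]$. Divide by $1-a$ and let $a\to1$. The left side
tends to $\D(v)$, and Claim 3 follows.

\medskip
By (\ref{bounds}), $b-S(u)\ge0.46$. By Gr\"unbaum's inequality,
$\Prob(t\le S(u))\ge1/e$. The Cauchy--Schwarz inequality and Claims 2 and 3 give
\[
 \D(v)\ge0.46\,z\,\frac{\Prob(t\le S(u))^2}{\E\ell}
 \ge\frac{0.46\,z^2}{2e^2(z+1)^2}\ge\frac{0.46}{8e^2}>\frac1{130}.\qedhere
\]
\end{proof}

\section{Point Centers and the Central Fiber}

In Sections 4.1 and 4.2, $v$ is a special valuation centered at a closed point
$x$, with $T(v)=n+1$. We omit $v$ from $A,S,T,\D$.

\subsection{Poles of Initial Forms}

Put $w=v(\fm_x)$ and $w'=A-(n-1)w$.

\begin{lemma}\label{izumi}
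For $f\in\fm_x$ we have $v(f)\le w'\ord_xf$. In particular, $w\le A/n$.
\end{lemma}
\begin{proof}
General smooth divisors $H_1,\dots,H_{n-1}$ through $x$ cut out a smooth curve
on which $f$ has order $\ord_xf$. By inversion of adjunction,
$(M,\sum H_i+\frac1{\ord_xf}\operatorname{div}f)$ is log canonical at $x$. So
$A\ge(n-1)w+v(f)/\ord_xf$.
\end{proof}

Let $\Gamma=\gr_v\OO_{M,x}$, and let $\be$ be a local frame of $L$ at $x$. Then
$\gr_vR_m\subset\Gamma\be^m$. For large $m$, the element $\be^m$ is the initial
form of a section not vanishing at $x$. Since $L$ is ample, $\Gamma$ is the
coordinate ring of the affine open set $U=\{\be^m\ne0\}\subset M_0$. Write
\[
 B=\tfrac1m\operatorname{div}(\be^m)=\sum_Fd_FF,\qquad d_F>0.
\]
The prime divisors $F$ are $\mathbb C^*$-invariant. For $g\in\Gamma$, let
$\sigma_F(g)=-\ord_Fg\in\mathbb Z$. For divisible $m$,
\begin{equation}\label{pole}
 g\be^m\in\gr_vR_m\iff\sigma_F(g)\le md_F\ \text{ for all }F.
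\end{equation}
Taking powers shows that ``$\Rightarrow$'' holds for every $m$.

A nonzero homogeneous $g$ of weight $j>0$ is not constant, so it has a pole.
Define
\[
 \eps(g)=\min\Big\{\frac{j\,d_F}{\sigma_F(g)}:\ \sigma_F(g)>0\Big\},
\]
and call $F$ \emph{extremal for $g$} if it attains the minimum. For divisible
$m$,
\[
 s_g=g^{m\eps(g)/j}\,\be^m
\]
is a section of weight $m\eps(g)$ which does not vanish along an extremal $F$.
In particular, $\eps(g)\le T$. Let $\eps=\min_g\eps(g)$. The minimum is attained
on a finite set of generators of $\Gamma$. By (\ref{pole}),
\begin{equation}\label{onto}
 R_m\longrightarrow\OO_{M,x}/\{v>m\eps\}\quad
 \text{is surjective for divisible }m.
\end{equation}

\begin{lemma}\label{small}
If $A+\eps<\lambda<T$, then there is a pair $P\ge v$ with $A(P)\le\lambda$.
\end{lemma}
\begin{proof}
Suppose not. By Lemma \ref{lift}, $\J(\fb_k^{1/k})$ has a finite zero set for
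some $k$, where $\fb_k=\fb_k(v,\lambda)$. Take $m$ divisible, and let $\fc$ be
the base ideal of $\{v\ge m\eps\}\subset R_m$. By (\ref{onto}), the initial ideal
of $\fc$ in $\Gamma$ contains a power of each generator. So $x$ is an isolated
zero of $\fc$.

Choose $\vartheta<1$ with $\vartheta\lambda>A+\eps$, and put
$I=\J(\fb_k^{\vartheta/k}\fc^{(m-1)/m})$. Then
\[
 v(I)\ge\vartheta\lambda+(m-1)\eps-A>m\eps,
\]
and $x$ is an isolated zero of $I$. Nadel vanishing gives
$H^1(M,(m-1)L\otimes I)=0$. So $R_{m-1}$ also surjects onto
$\OO_{M,x}/\{v>m\eps\}$. Take $g$ with $\eps(g)=\eps$. We conclude that
$s_g/\be\in\gr_vR_{m-1}$. This contradicts (\ref{pole}) along an extremal $F$.
\end{proof}

\begin{lemma}\label{curve}
Every component $F$ of $B$ satisfies $d_F\ge\eps/w'$.
\end{lemma}
\begin{proof}
By (\ref{onto}) and Lemma \ref{izumi}, $mL$ separates
$\lfloor m\eps/w'\rfloor$-jets at $x$ for divisible $m$. So every curve $C$
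through $x$ has $L\cdot C\ge\eps/w'$. It remains to find one with
$L\cdot C\le d_F$.

Let $\tau:\mathcal M\to\mathbb A^1$ be the test configuration. The natural map
$\mathcal M\dashrightarrow M$ is regular outside $M_0$. It is also regular along
$U$ and sends $U$ to $x$. Indeed, if $s,s_0\in R_m$ and $s(x)=0\ne s_0(x)$, then
$s/s_0$ is regular near $U$ and vanishes on $U$.

At a general point $q\in F$, both $M_0$ and $\mathcal M$ are smooth. Take a
smooth surface germ $\Sigma\ni q$ transversal to $M_0$, such that
$\Sigma_0=\Sigma\cap M_0$ is transversal to $F$ in $M_0$. Blowing up points over
$q$, we get a morphism $\pi:\Sigma'\to M$. It contracts the strict transform of
$\Sigma_0$ to $x$. Let $C_i$ be the exceptional curves, and let $b_i\ge1$ be
their multiplicities in $\operatorname{div}\tau$.

Let $H\in|mL|$ be general. The closure of $H\times\mathbb C^*$ in $\mathcal M$
cuts out $mB$ on $M_0$. Its restriction to $\Sigma$ has strict transform
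$\pi^*H$. By the projection formula,
\[
 md_F=\sum_ib_i\,(\pi^*H\cdot C_i).
\]
So some $C_i$ is not contracted. The curve $\bigcup C_i$ is connected and meets
the strict transform of $\Sigma_0$. Hence some curve $\pi(C_i)$ passes through
$x$, and its degree is at most $d_F$.
\end{proof}

\subsection{An Estimate on the Okounkov Body}

\begin{proposition}\label{convex}
Suppose $\delta(M_0)\ge\delta_0$. Let $F$ be extremal for $g$, and put
$\theta=\eps(g)/T$. Then $\delta_0d_F\le n+1$. If $\theta<1$ and
$\delta_0d_F\ge\eps(g)/K$ for some $K\ge1$, then
\begin{equation}\label{key}
 \exp\Big(-2\,\frac{K-\theta}{1-\theta}\Big)\le
 \D\Big(\frac2{\eps(g)}+\frac{10\,\theta}{T-\eps(g)}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Choose an admissible flag on $M_0$ starting with $F$. To each homogeneous
section in $\gr_vR_m$ attach its weight and its flag valuation, divided by $m$.
This gives $\dim R_m$ points in a fixed bounded subset of $\mathbb R^{n+1}$. By
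\cite{KK}, they equidistribute in an $n$-dimensional convex body $\Delta$.

Take the point given by $\be^m$ as the origin, and let $p\in\Delta$ be the point
given by $s_g$. The weight defines a linear function $t$, and $\ord_F/d_F$
defines an affine function $\chi$. They satisfy
\[
 0\le t\le T,\quad\E t=S,\quad t(p)=\theta T,\qquad
 \chi\ge0,\quad\chi(0)=1,\quad\chi(p)=0.
\]
Since $F$ is $\mathbb C^*$-invariant,
$\E\chi=S_{M_0}(F)/d_F\le1/(\delta_0d_F)$.

Write a uniformly distributed point of $\Delta$ as $ry$, with
$y\in\partial\Delta$ and $r\in[0,1]$. Then $r$ and $y$ are independent, and $r$
has density $nr^{n-1}$. The law of $y$ is
$(y\cdot\mathbf n)\,d\mathrm{Area}/(n\vol\Delta)$, where $\mathbf n$ is the
outer normal. Thus
\begin{equation}\label{cone}
 \E(1-r)=\tfrac1{n+1},\qquad\D=n\,\E\,[T-t(y)].
\end{equation}
As $\chi(ry)\ge1-r$, the first assertion follows.

Now define the linear function
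\[
 \xi=\frac{(n+1)\theta}{1-\theta}\Big(\chi-1+\frac tT\Big),
 \qquad\xi(p)=-(n+1)\theta.
\]
We have $\E\chi\le\frac K{(n+1)\theta}$ and $1-\frac ST\ge\frac1{n+1}$, which
bounds $\E\xi$. The inequality $\chi\ge0$ and (\ref{cone}) bound the negative
part $\xi_-$ on the boundary:
\begin{equation}\label{xi}
 \E\xi\le N:=\frac{K-\theta}{1-\theta},\qquad
 Q:=\E\,\xi_-(y)\le\frac{n+1}n\cdot\frac{\theta\,\D}{(1-\theta)T}.
\end{equation}

Let $\zeta(s)=e^{-2s}$ for $s\ge0$, and $\zeta(s)=\min\{1-2s,2\}$ for $s\le0$.
Put $\Xi=(T-t)\zeta(\xi)$, so that $0\le\Xi\le2(T-t)$. Convexity gives
$p\cdot\mathbf n\le y\cdot\mathbf n$ on $\partial\Delta$. By the divergence
theorem and (\ref{cone}),
\begin{equation}\label{div}
 \E\,\partial_p\Xi\le n\,\E\,\Xi(y)\le2\D.
\end{equation}
On the other hand, $T-t(ry)\ge(1-r)T$, so
\[
 \frac{\partial_p\Xi}{\theta T}\ge(n+1)(1-r)|\zeta'(\xi)|-\zeta(\xi).
\]
Fix $y$, and average the right side over $r$.
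\begin{itemize}
\item If $\xi(y)\ge0$, then $|\zeta'|=2\zeta$, and both $1-r$ and
$\zeta(r\xi(y))$ decrease in $r$. By Chebyshev's integral inequality, the
average is at least that of $e^{-2\xi}$.
\item If $-\frac12\le\xi(y)<0$, then $|\zeta'|=2$, and the average is at least
$1-2\xi_-(y)$.
\item If $\xi(y)<-\frac12$, the average is at least $-2\ge1-6\xi_-(y)$.
\end{itemize}
With (\ref{div}), this yields $\frac{2\D}{\theta T}\ge\E e^{-2\xi_+}-6Q$. We
have $\E\xi_+\le N+Q$ and $N\ge1$. So Jensen's inequality gives
\[
 \E e^{-2\xi_+}\ge e^{-2N}(1-2Q)\ge e^{-2N}-\tfrac23Q.
\]
Hence $e^{-2N}\le\frac{2\D}{\theta T}+\frac{20}3Q$. Now (\ref{xi}) and
$\frac{n+1}n\le\frac32$ give (\ref{key}).
\end{proof}

\subsection{Proof of the Gap Estimate}

\begin{proof}[Proof of Theorem \ref{t4}]
Scale $v$ so that $T=n+1$. Then $A\le S\le n$. By Proposition \ref{opt},
$\delta(M)\ge\delta_0\ge\frac{149}{150}$. Suppose the theorem fails, so that
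$\D\le\frac1{300}$ by (\ref{goal}).

\setcounter{claim}{0}
\begin{claim}
The center of $v$ is a point, and $\eps\ge\frac14$.
\end{claim}
By Proposition \ref{pos}, no pair $P\ge v$ has $A(P)\le A+\frac14$. So $(v,0)$
is not a pair, and the center is a point. Lemma \ref{small} with
$\lambda=A+\frac14$ gives $\eps\ge\frac14$.

\begin{claim}
$w'\le1.42$.
\end{claim}
Take $g\in\Gamma$ of weight $w$, and $F$ extremal for $g$. We have
$\sigma_F(g)\ge1$, and $w\le1$ by Lemma \ref{izumi}. So
\begin{equation}\label{int}
 d_F\ge\eps(g)/w\ge\eps(g).
\end{equation}
Suppose $T-\eps(g)>0.4$. Apply (\ref{key}) with $K=1/\delta_0$. Here
\[
 \frac{K-\theta}{1-\theta}=1+\frac{(K-1)T}{T-\eps(g)}<1.051.
\]
We obtain $0.12<e^{-2.102}\le\frac{8+25}{300}=0.11$, which is false. So
$\eps(g)\ge T-0.4$. By (\ref{int}) and the first assertion of Proposition
\ref{convex},
\[
 w\ge\frac{\delta_0\,\eps(g)}{n+1}\ge1-\frac{0.42}{n+1}.
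\]
Thus $w'\le n-(n-1)w\le1.42$.

\begin{claim}
$\eps>T/10$.
\end{claim}
Take $g$ with $\eps(g)=\eps$, and $F$ extremal for $g$. Lemma \ref{curve} and
Claim 2 give $\delta_0d_F\ge\eps/1.43$. Suppose $\theta=\eps/T\le\frac1{10}$.
Then $\frac{1.43-\theta}{1-\theta}<\frac32$, and (\ref{key}) gives
$0.049<e^{-3}\le\frac{8+1}{300}=0.03$. This is false, so Claim 3 holds.

\medskip
Since $x$ is a smooth point, $\vol(v)\ge(n/A)^n\ge1$ by \cite{dFEM}. By
Proposition \ref{gap},
\[
 V\le\frac{2n^n}{\delta_0^n}\le\frac89\cdot\frac{T^n}{0.98}<\frac{T^n}{1.1}.
\]
So (\ref{onto}) gives $\Prob(t\le\eps)=\vol(v)\eps^n/V\ge1.1\,(\eps/T)^n$. By
Lemma \ref{conc} and Claim 3,
\[
 \D\ge\eps\,(1.1^{1/n}-1)>\frac{n+1}{10}\cdot\frac{\log1.1}n>0.009.
\]
This contradicts $\D\le\frac1{300}$.
\end{proof}

\section{Convergence of K\"ahler Ricci Flow}

By Proposition \ref{flow}, convergence follows from the existence of a KE
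metric.

\subsection{General Flows}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose $M$ has no KE metric. Then $M\not\cong\CP^n$. Let $v$ be the
$G$-invariant valuation of Proposition \ref{opt}. We have
$A/T\ge\alpha_G(M)>a_n$, so
\[
 \delta(M_0)=\frac AS>\frac{n+1}n\,a_n=1-\frac1{300n(n+1)}>\delta_0.
\]
Theorem \ref{t4} gives $A\le S<a_nT$, a contradiction.

If $\alpha(M)>a_n$, then again $M\not\cong\CP^n$. The same argument excludes
$\delta(M)\le1$, so $M$ is K-stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
By Theorem \ref{t1}, it suffices to show $\alpha(M)>a_n$. Suppose not. Put
$c=\nu-\frac{n(n+3)}2$. Since $\nu>150n(n+1)^2(n+2)$,
\[
 \frac{c-1}\nu=1-\frac{(n+1)(n+2)}{2\nu}>\frac{n+1}n\,a_n.
\]
Fix $a\in(a_n,1)$ with $\frac{c-1}\nu>\frac{n+1}na$. There are an effective
$\mathbb Q$-divisor $H\sim_{\mathbb Q}L$ and a divisorial valuation $v$ with
$v(H)>A(v)/a$.

By Nadel vanishing, $h^0(mL\otimes\J(cH))$ is a polynomial of degree $n$ for
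$m\ge c$. So there is a nonzero section $s$ for some $m\in\{c,\dots,c+n\}$. It
satisfies
\[
 v(s)\ge c\,v(H)-A(v)>\frac{c-1}aA(v)>\nu\,\frac{n+1}nA(v).
\]
Since $\nu-m\ge\frac{n(n+1)}2$, the ample bundle $(\nu-m)L$ is base point free
by \cite{AS}. So $sR_{\nu-m}\subset R_\nu$ has dimension at least $n+1$. Hence
$\alpha_{\nu,k}<\frac n{n+1}$ for all $k\le n+1$, a contradiction.
\end{proof}

\subsection{Tamed Flows}

\begin{proof}[Proof of Theorem \ref{t2}]
Suppose $M$ has no KE metric. Let $v$, $W$ and $M_\infty$ be as in Proposition
\ref{flow}. Here we do not rescale $v$.

\setcounter{claim}{0}
\begin{claim}
$A>a_nT$.
\end{claim}
Sections of $K_M^{-\nu}$ of unit $L^2$-norm are uniformly bounded along the flow
\cite[Lemma 3.1]{CW1}. So orthonormal bases subconverge on the regular part of
$M_\infty$ to sections of $-\nu K_{M_\infty}$. By the tamed condition, the sum
of their squared norms has a positive lower bound. The limit metric has bounded
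potentials, so these sections have no common zero.

Therefore the anticanonical ring of $M_\infty$ is integral over the subring
generated in degree $\nu$. The largest ratio of weight to degree is then
attained in degree $\nu$. An equivariant special degeneration preserves the
weights in each degree, by Kawamata--Viehweg vanishing. So some nonzero
$s\in R_\nu$ has $v(s)=\nu T$, and $A/T\ge\alpha_{\nu,1}>a_n$.

\medskip
If $\delta(M)=1$, Claim 1 contradicts Theorem \ref{t4}. So assume
$\delta(M)<1$. Minimality of $v$ among its multiples gives
\[
 A=\E[te^{-t}]\,/\,\E e^{-t}<S.
\]

\begin{claim}
$T<\frac1{60}$.
\end{claim}
Let $\mu(s)$ be the mean of the probability measure on $[0,1]$ proportional to
$r^{n-1}e^{-sr}dr$. By the Brunn--Minkowski inequality, the density of $t$
divided by $t^{n-1}$ is nonincreasing. So $A/T\le\mu(T)$.

The derivative $-\mu'(s)$ is the variance of this measure. Its density is at
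least $e^{-s}$ times the density for $s=0$. Hence
\[
 -\mu'(s)\ge\frac{e^{-s}\,n}{(n+1)^2(n+2)}\ge\frac{e^{-s}}{2(n+1)^2}.
\]
If $T\ge\frac1{60}$, then
$\mu(T)\le\frac n{n+1}-\frac{e^{-1/60}}{120(n+1)^2}<a_n$. This contradicts
Claim 1, so Claim 2 holds.

\medskip
Since $A+\log\E e^{-t}<0$, the weight $e^{-t}/\E e^{-t}$ is at least $e^{A-T}$.
The number $\min\{1,\delta(W)\}$ can be computed with $\mathbb T$-invariant
valuations \cite{Zh}. Thus
\[
 \delta(W)\ge e^{A-T}\ge1-\frac{1-a_n}{60}>\delta_0.
\]
Perturb the vector defining the grading to a nearby rational vector of the torus
$\mathbb T$. This gives a special valuation with the same central fiber $W$, and
$A,S,T$ vary continuously (see \cite{LXZ,HL}). The strict inequalities
$a_nT<A<S$ persist, which contradicts Theorem \ref{t4}.
\end{proof}

\subsection{Manifolds of Small Degree}

\begin{proposition}\label{free}
Suppose $|-K_M|$ is base point free and $V\le(n/2)^n$. If
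$\alpha_G(M)\ge\frac{n-1}n$, then the flow converges to a KE metric
exponentially fast.
\end{proposition}

\begin{proof}
Suppose $M$ has no KE metric. Take the $G$-invariant valuation $v$ of
Proposition \ref{opt}, scaled so that $T=n+1$. Then $A\le S\le n$. Let $x$ be a
closed point of its center, and put $\lambda=\frac n{n+1}$. The ideal
$\fa=\{v\ge m\lambda\}\subset\OO_{M,x}$ has $\lct(\fa)\le\frac{n+1}m$.

As in \cite{dFEM}, pass to the monomial ideal $\fa'$ of lowest terms, for an
order refining the degree. Then $\lct(\fa')\le\lct(\fa)$. By Howald's formula
(see \cite{La}), there are weights $\omega_i\ge0$ with $\sum\omega_i=1$, such
that $\omega\cdot\beta\ge\frac m{n+1}$ for every exponent $\beta$ of $\fa'$. So
the monomials with $|\beta|\le k$ and $\omega\cdot\beta<\frac m{n+1}$ are
linearly independent modulo $\fa+\fm_x^{k+1}$.

Since $L$ is ample and free, its Seshadri constants are at least one. So $mL$
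separates $k$-jets at $x$, with $k=m-o(m)$. The hyperplane
$\omega\cdot\beta=\frac m{n+1}$ passes through the barycenter of the simplex
$\{|\beta|\le m\}$. By Gr\"unbaum's inequality,
$V\cdot\Prob(t\le\lambda)\ge\lambda^n$. Apply Lemma \ref{conc} with
$\rho=\frac2{n+1}$ and $\theta=\frac n{(n+1)^2}$:
\[
 \D\ge\frac{(n+2)(n+3)}{(n+1)^2}>\frac Tn.
\]
Hence $\alpha_G(M)\le A/T\le S/T<\frac{n-1}n$, a contradiction.
\end{proof}

\end{document}
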